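\documentclass[10pt,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage[all]{xy}
\usepackage{amssymb,amsmath,bbm,a4wide}

\title{Orientable homotopy modules by scanning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{thmi}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\newcommand{\SH}{SH(k)}
\newcommand{\DM}{DM(k)}
\newcommand{\hmod}{\Pi_*(k)}
\newcommand{\hmtr}{\Pi_*^{tr}(k)}
\newcommand{\ZZ}{\mathbb Z}
\renewcommand{\AA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G_m}
\newcommand{\LL}{\mathbb L}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbf H}
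\newcommand{\un}{\mathbbm 1}
\newcommand{\uK}{\underline K^M_*}
\newcommand{\Ztr}{\ZZ^{tr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cor}{Cor}

\begin{document}

\begin{abstract}
We give a short proof of D\'eglise's theorem, conjectured by Morel: over a perfect field, homotopy modules with transfers are the homotopy modules on which the Hopf map vanishes. We deduce it from a projection formula for the functor which forgets transfers. This formula reduces to open subsets of affine space, where it follows from one commutative diagram built on a scanning map. It also identifies Voevodsky's motives with modules over motivic cohomology, without inverting the characteristic.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Over a perfect field $k$, the stable homotopy category $\SH$ and Voevodsky's category of motives $\DM$ each carry a homotopy $t$-structure. The heart of the first is Morel's category $\hmod$ of \emph{homotopy modules}. The heart of the second is the category $\hmtr$ of \emph{homotopy modules with transfers}. Morel computed the unit object of $\hmod$ and found that killing the Hopf map $\eta$ turns it into unramified Milnor K-theory, which is the unit of $\hmtr$. He conjectured in \cite{Mor04} that $\eta$ accounts for the whole difference between the two hearts. This was proved by F.~D\'eglise, in the following form, where $\gamma_*:\hmtr\to\hmod$ forgets the transfers.

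\begin{thmi}[\cite{Deg13}]
\begin{enumerate}
\item The functor $\gamma_*$ identifies $\hmtr$ with the full subcategory of $\hmod$ on which $\eta$ vanishes.
\item It preserves tensor products, and induces a monoidal equivalence between $\hmtr$ and the category of modules over unramified Milnor K-theory in $\hmod$.
\end{enumerate}
\end{thmi}

D\'eglise's proof goes through Rost's cycle modules. He uses Gysin morphisms to put the operations of a cycle premodule on the values of a homotopy module at function fields, and checks Rost's relations. He then computes the differentials of the coniveau spectral sequence, and appeals to the equivalence of \cite{Deg11} between cycle modules and $\hmtr$. Later work extended the theorem to homotopy modules with arbitrary action of $\eta$. Feld \cite{Fel21} does so with Milnor--Witt cycle modules. Ananyevskiy and Neshitov \cite{AN19} use framed correspondences, over infinite perfect fields of characteristic different from $2$. In all these proofs, transfers are constructed on a given homotopy module and their properties are then verified.

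\bigskip

We shall not construct any transfer. Let $(\gamma^*,\gamma_*)$ be the adjunction between $\SH$ and $\DM$, and let $\HH$ be the motivic cohomology spectrum. We prove that the assembly map
\begin{equation}\tag{$*$}\label{eq:star}
\E\wedge\HH\longrightarrow\gamma_*\gamma^*\E
\end{equation}
is an isomorphism for every spectrum $\E$. For $\E$ in the heart, applying $\pi_0$ shows that adding transfers to $\E$ amounts to dividing it by $\eta$. The theorem follows in a few lines.

That deduction is formal, and we claim no novelty for it. The map \eqref{eq:star} was studied by R\"ondigs and {\O}stv{\ae}r \cite{RO08}. It is invertible when $\E$ is dualizable, and in characteristic $0$ resolution of singularities shows that dualizable spectra generate $\SH$. In characteristic $p$, Hoyois, Kelly and {\O}stv{\ae}r \cite{HKO17} use alterations instead, at the price of inverting $p$. The axiomatic treatment of \cite{EK20} and the recent extension to general bases in \cite{Zha26} also invert $p$. To our knowledge, \eqref{eq:star} was not known to be invertible integrally in positive characteristic, so this route did not lead to the full theorem.

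Our argument uses other generators. By homotopy purity, $\SH$ is generated by the twists of the open subsets $U$ of affine spaces. For such a $U\subset\AA^n$ one can write down an inverse to \eqref{eq:star}. Given a point $x$ of $\PP^n$ and a finite cycle $Z$ on $U$, translate $Z$ by $-x$, keep only what meets the origin, and label the result by $x$. The label lies in $U$ whenever anything is kept.

This is an algebraic version of the scanning map of Segal \cite{Seg73} and McDuff \cite{McD75}. It is built on a Pontryagin--Thom collapse, of the kind which underlies Voevodsky's framed correspondences (see \cite{GP21}). It is well defined because the support of a finite correspondence is proper over the source. A related use of supports occurs in \cite[\S 6.3]{CD19}, where Cisinski and D\'eglise show that forgetting transfers commutes with extension by zero.

\bigskip

Besides the basic properties of the two categories and their $t$-structures, we use three results: homotopy purity, Voevodsky's cancellation theorem, and the description \eqref{eq:Morel} of $\pi_0(\HH)$, which rests on Morel's computation. All three are also inputs of \cite{Deg13}, and no result proved in that paper is used. Section \ref{sec:conj} recalls the definitions and states the theorem. Section \ref{sec:prep} describes the assembly map and the collapse map. The proof is in Section \ref{sec:proof}; its only geometric step is Lemma \ref{lm:scan}. Section \ref{sec:comments} records the consequence for $\HH$-modules.

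\section*{Notations and conventions}

We fix a perfect field $k$, of any characteristic. Smooth schemes are separated and of finite type over $k$, and sheaves are Nisnevich sheaves on smooth schemes. Monoidal means symmetric monoidal. We index $t$-structures homologically and write $\pi_0$ for the homology functor with values in the heart.

For a subscheme $Y'$ of $Y$, we write $Y/Y'$ for the quotient pointed sheaf, with $Y/\emptyset=Y_+$. We put $T=\AA^1/(\AA^1-0)$, so that $T^m:=T^{\wedge m}=\AA^m/(\AA^m-0)$. A pointed sheaf and its suspension spectrum are denoted by the same symbol.

The group $\Cor(X,Y)$ of finite correspondences is free on the \emph{prime} ones: the integral closed subschemes of $X\times Y$ which are finite and surjective over a connected component of $X$. The support of a correspondence $Z$ is denoted by $|Z|$.

\section{Morel's conjecture}\label{sec:conj}

\subsection{Spectra and motives}

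\begin{num}\label{num:adj}
The category $\SH$ is the homotopy category of symmetric $T$-spectra \cite{Jar00}, and $\DM$ is its analogue with transfers. They are related by an adjunction of triangulated categories
\begin{equation}\label{eq:adj}
\gamma^*:\SH\rightleftarrows\DM:\gamma_*
\end{equation}
in which $\gamma^*$ is monoidal (\cite[\S 2]{RO08}, \cite[\S 2.1]{HKO17}). The spectra $X_+\wedge T^m$, for $X$ smooth and $m\in\ZZ$, are compact generators of $\SH$. Their images $M(X)(m)[2m]$ are compact generators of $\DM$. Hence $\gamma_*$ commutes with direct sums. By definition, $\HH=\gamma_*\un$. We denote its unit by $u:S^0\to\HH$.
\end{num}

\subsection{Homotopy modules}

\begin{num}\label{num:hearts}
For an abelian sheaf $F$, let $F_{-1}(X)$ be the kernel of the restriction $F(X\times\GG)\to F(X\times 1)$. A \emph{homotopy module} is a sequence $(F_n)_{n\in\ZZ}$ of abelian sheaves with $\AA^1$-invariant cohomology, together with isomorphisms $F_n\simeq(F_{n+1})_{-1}$. If the sheaves have transfers and the isomorphisms respect them, one speaks of a \emph{homotopy module with transfers}.

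The resulting categories $\hmod$ and $\hmtr$ are the hearts of the homotopy $t$-structures on $\SH$ and $\DM$ (\cite[\S 5.2]{Mor04}, \cite[\S 5.2]{Deg11}). The non-negative parts are generated by the spectra $X_+\wedge\GG^{\wedge n}$, for $X$ smooth and $n\in\ZZ$, and by their images under $\gamma^*$. The functor $\gamma_*$ is $t$-exact. On the hearts it forgets the transfers, so it is conservative there.

It follows that $\gamma^*$ and both tensor products preserve non-negative objects. Each heart thus inherits a right exact tensor product, written $\otimes$, for which $\pi_0$ is monoidal on non-negative objects. We obtain an adjunction
\begin{equation}\label{eq:adj0}
\gamma^*_0:\hmod\rightleftarrows\hmtr:\gamma_*
\end{equation}
whose left adjoint $\gamma_0^*=\pi_0\gamma^*$ is monoidal.
\end{num}

\begin{num}
The Hopf map $\eta:\GG\to S^0$ is the desuspension of the projection $\AA^2-0\to\PP^1$. The spectrum $\HH$ is non-negative, $\pi_0(\HH)$ is the unramified Milnor K-theory sheaf $\uK$, and the sequence
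\begin{equation}\label{eq:Morel}
\pi_0(\GG)\xrightarrow{\ \eta\ }\pi_0(S^0)\xrightarrow{\ u\ }\uK\longrightarrow 0
\end{equation}
is exact in $\hmod$.\footnote{This combines Morel's identification of $\pi_0(S^0)$ with Milnor--Witt K-theory (\cite[\S 6]{Mor04}, \cite{Mor12}), the relation $K^{MW}_*/\eta=K^M_*$, and the isomorphism $H^{n,n}(E)\simeq K_n^M(E)$ for a field $E$ (\cite[Th.~5.1]{MVW06}).}
\end{num}

\begin{df}
A homotopy module $F$ is \emph{orientable} if the map $1\otimes\eta:F\otimes\pi_0(\GG)\to F$ is zero.
\end{df}

\subsection{The statement}

\begin{thm}\label{thm:main}
\begin{enumerate}
\item The functor $\gamma_*:\hmtr\to\hmod$ is fully faithful. A homotopy module belongs to its essential image if and only if it is orientable.
\item For all $G,G'$ in $\hmtr$, the canonical map $\gamma_*G\otimes\gamma_*G'\to\gamma_*(G\otimes G')$ is an isomorphism. The functor $\gamma_*$ induces a monoidal equivalence from $\hmtr$ to the category of $\uK$-modules in $\hmod$.
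\end{enumerate}
\end{thm}

\section{Preparations}\label{sec:prep}

\subsection{The assembly map}

\begin{num}\label{num:assembly}
For a spectrum $\E$ and a motive $M$, the counit $\gamma^*\gamma_*M\to M$ gives by adjunction a map
$$
\alpha_{\E,M}:\E\wedge\gamma_*M\longrightarrow\gamma_*(\gamma^*\E\otimes M).
$$
The \emph{assembly map} is $\alpha_\E=\alpha_{\E,\un}:\E\wedge\HH\to\gamma_*\gamma^*\E$. The following properties hold for any monoidal adjunction.
\begin{itemize}
\item[(A1)] The composite $\alpha_\E\circ(1\wedge u)$ is the unit $\E\to\gamma_*\gamma^*\E$.
\item[(A2)] One has $\alpha_{\E\wedge\F}=\alpha_{\E,\gamma^*\F}\circ(1\wedge\alpha_\F)$.
\item[(A3)] If $\E$ is $\wedge$-invertible, then $\alpha_{\E,M}$ is an isomorphism.
\end{itemize}
For (A3), note that maps from a spectrum $\F$ to either side are identified with maps $\gamma^*(\F\wedge\E^{-1})\to M$.
\end{num}

\begin{num}\label{num:L}
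We recall the usual model for these maps, as in \cite{RO08}. Let $\Ztr$ be left adjoint to the forgetful functor from sheaves with transfers to pointed sheaves of sets. It is monoidal. The adjunction \eqref{eq:adj} is obtained by applying this pair of functors termwise to symmetric spectra and deriving.

Write $L(A)$ for the pointed sheaf underlying $\Ztr(A)$. There are natural and associative maps $L(A)\wedge L(B)\to L(A\wedge B)$. Together with the unit $A\to L(A)$, they make
$$
\LL(A)=\big(L(A\wedge T^m)\big)_{m\geq0}
$$
a symmetric $T$-spectrum, and they give natural and associative maps of spectra
$$
a_{A,B}:A\wedge\LL(B)\longrightarrow\LL(A\wedge B).
$$

Call a pointed sheaf \emph{elementary} if it has the form $Y/Y'$, where $Y$ is smooth and $Y'$ is an open or a smooth closed subscheme. Then $L(Y/Y')$ is the sheaf associated with
$$
X\longmapsto\Cor(X,Y)/\Cor(X,Y').
$$
This group is free on the prime correspondences not contained in $X\times Y'$. On such sections, $a$ is induced by $(x,Z)\mapsto x\times Z$. Here, for $x:X\to Y_1$ and $Z\in\Cor(X,Y_2)$, we denote by $x\times Z$ the image of $Z$ under the closed immersion
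$$
X\times Y_2\to X\times Y_1\times Y_2,\qquad (t,y)\mapsto(t,x(t),y).
$$
\end{num}

\begin{lm}\label{lm:model}
For $A$ elementary, there is an isomorphism $\gamma_*\gamma^*A\simeq\LL(A)$ in $\SH$, natural for morphisms of pointed sheaves. If $A$, $B$ and $A\wedge B$ are elementary, it identifies $\alpha_{A,\gamma^*B}$ with $a_{A,B}$.
\end{lm}
\begin{proof}
The spectrum $\LL(A)$ and the map $a_{A,B}$ are the underived versions of $\gamma_*\gamma^*A$ and $\alpha_{A,\gamma^*B}$. Smashing with a pointed sheaf preserves weak equivalences. So it suffices to check that neither adjoint needs to be derived on the objects in question.

Let $A=Y/Y'$ and $V=\AA^m-0$. The sheaf $A\wedge T^m$ is the total homotopy cofibre of the cartesian square formed by the subschemes $Y'\times\AA^m$ and $Y\times V$ of $Y\times\AA^m$. The derived functor of $\Ztr$ therefore sends it to the complex
$$
\Cor(-,Y'\times V)\to\Cor(-,Y'\times\AA^m)\oplus\Cor(-,Y\times V)\to\Cor(-,Y\times\AA^m).
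$$
A prime correspondence which lies in both subschemes lies in their intersection. Hence this complex is a resolution of $\Ztr(A\wedge T^m)$, and $\gamma^*A$ is represented by $(\Ztr(A\wedge T^m))_m$.

The cancellation theorem \cite[Cor.~4.10]{Voe10a} states that the Tate twist is fully faithful on effective motives. Thus a termwise fibrant replacement of this spectrum with transfers is already an $\Omega$-spectrum, and can be used to compute $\gamma_*$. Forgetting transfers preserves $\AA^1$-weak equivalences of simplicial objects (\cite[Th.~1.7]{Voe10b}, \cite[\S 2.1]{HKO17}). So the result is termwise weakly equivalent to $\LL(A)$.
\end{proof}

\subsection{The collapse map}

\begin{num}\label{num:collapse}
Let $n\geq1$ and let $U$ be an open subscheme of $\AA^n=\PP^n-\PP^{n-1}$. Put $P=\PP^n/\PP^{n-1}$. It is weakly equivalent to $T^n$ (\cite[\S 3, Cor.~2.18]{MV99}), hence invertible in $\SH$.

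Let $\Delta\subset\PP^n\times U$ be the closed subscheme of pairs $(x,y)$ with $x=y$. The open subschemes $U\times U$ and $(\PP^n\times U)-\Delta$ cover $\PP^n\times U$. Map the first one to $U_+\wedge T^n$ by $(x,y)\mapsto(x,y-x)$, and send the second one to the base point. These maps agree on the intersection, where $y-x\neq0$. The second open subscheme contains $\PP^{n-1}\times U$, so we obtain a morphism of pointed sheaves
$$
c:P\wedge U_+\longrightarrow U_+\wedge T^n.
$$
\end{num}

\begin{lm}\label{lm:collapse}
The map $c$ is an $\AA^1$-weak equivalence.
\end{lm}
\begin{proof}
It is the composite
$$
\frac{\PP^n\times U}{\PP^{n-1}\times U}\longrightarrow
\frac{\PP^n\times U}{(\PP^n\times U)-\Delta}\xleftarrow{\ \sim\ }
\frac{U\times U}{(U\times U)-\Delta}\xrightarrow{\ \sim\ }
\frac{U\times\AA^n}{U\times(\AA^n-0)}.
$$
The last two maps are isomorphisms of sheaves by Zariski excision. Indeed, $(x,y)\mapsto(x,y-x)$ is an open immersion of $U\times U$ into $U\times\AA^n$ which takes $\Delta$ onto $U\times0$. For the first map, the translation $(x,y)\mapsto(x-y,y)$ extends to an automorphism of $\PP^n\times U$ fixing $\PP^{n-1}\times U$. It identifies the inclusion of $\PP^{n-1}\times U$ in $(\PP^n\times U)-\Delta$ with its inclusion in $(\PP^n-0)\times U$. The latter is the zero section of a line bundle.
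\end{proof}

\section{The proof}\label{sec:proof}

\subsection{Scanning}

\begin{num}
With the notation of \ref{num:collapse}, consider the solid arrows of the following diagram of spectra:
\begin{equation}\label{eq:diagram}
\begin{split}
\xymatrix@C=44pt@R=24pt{
P\wedge U_+\wedge\LL(S^0)\ar[r]^-{f=1\wedge a}\ar[d]_{c\wedge1}
 & P\wedge\LL(U_+)\ar[r]^-{a}\ar@{-->}[d]^{s}
 & \LL(P\wedge U_+)\ar[d]^{\LL(c)} \\
U_+\wedge T^n\wedge\LL(S^0)\ar[r]_-{1\wedge a}
 & U_+\wedge\LL(T^n)\ar[r]_-{g=a}
 & \LL(U_+\wedge T^n).
}
\end{split}
\end{equation}
The outer rectangle commutes because $a$ is associative and natural.
\end{num}

\begin{lm}\label{lm:scan}
There is a morphism of spectra $s$ which makes both squares of \eqref{eq:diagram} commute.
\end{lm}
\begin{proof}
We show that, in each level $m$, the map $g$ is a monomorphism of sheaves whose image contains that of $\LL(c)\circ a$. This defines a morphism of spectra $s$ for which the right square commutes. The left square then commutes too, since it does so after composition with $g$.

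\smallskip
\noindent(1) \textit{The map $g$ is a monomorphism.} We can check this before sheafification, over a connected smooth scheme $X$. Put $N=n+m$. A section of the source other than the base point is a pair $(x,W)$. Here $x:X\to U$ is a morphism, and $W=\sum n_iW_i$ is a non-zero combination of distinct prime correspondences $W_i\subset X\times\AA^N$ which meet $X\times0$. Its image is $\sum n_i(x\times W_i)$. The $x\times W_i$ are distinct prime correspondences which meet $X\times U\times0$, so this image is non-zero. It determines $W$, by projection to $X\times\AA^N$. It also determines $x$: as $W_i$ is surjective over $X$, the projection of $x\times W_i$ to $X\times U$ is the graph of $x$.

\smallskip
\noindent(2) \textit{The map $\LL(c)\circ a$ lands in the image of $g$.} A section of $P\wedge L(U_+\wedge T^m)$ is locally given by a morphism $x:X\to\PP^n$ and a correspondence $Z\in\Cor(X,U\times\AA^m)$. Its image $\sigma$ is obtained by applying $c$ to
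$$
x\times Z\in\Cor(X,\PP^n\times U\times\AA^m).
$$
Let $D\subset X$ be the image of the closed subset
$$
\{(t,y,v)\in|Z|\ :\ y=x(t)\}.
$$
Since $|Z|$ is finite over $X$, the set $D$ is closed. It is contained in $x^{-1}(U)$. Therefore $X$ is covered by the open subsets $X-D$ and $x^{-1}(U)$, and it is enough to consider $\sigma$ over each of them.

Over $X-D$, the cycle $x\times Z$ is a correspondence to $((\PP^n\times U)-\Delta)\times\AA^m$. The map $c$ sends $(\PP^n\times U)-\Delta$ to the base point, so $\sigma=0$.

Over $x^{-1}(U)$, the cycle $x\times Z$ is a correspondence to $U\times U\times\AA^m$, where $c$ is given by $(x,y)\mapsto(x,y-x)$. Let $Z-x$ be the correspondence to $\AA^n\times\AA^m$ obtained from $Z$ by the translation $(t,y,v)\mapsto(t,y-x(t),v)$. Then $\sigma$ is the class of $x\times(Z-x)$, that is, $\sigma=g(x,Z-x)$.
\end{proof}

\subsection{The projection formula}

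\begin{thm}\label{thm:proj}
For every spectrum $\E$, the assembly map $\alpha_\E:\E\wedge\HH\to\gamma_*\gamma^*\E$ is an isomorphism.
\end{thm}
\begin{proof}
Let $\mathcal C$ be the class of spectra $\E$ for which $\alpha_\E$ is an isomorphism. Since $\gamma_*$ commutes with sums, $\mathcal C$ is a localizing subcategory of $\SH$. By (A2) and (A3), it is stable under smash product with invertible spectra. It remains to show that it contains $Y_+$ for every smooth scheme $Y$.

\smallskip
\noindent(1) \textit{Open subschemes of affine space.} Let $U\subset\AA^n$ be open. We read diagram \eqref{eq:diagram} in $\SH$ by means of Lemma \ref{lm:model}; the sheaves $S^0$, $U_+$, $P$, $T^n$, $P\wedge U_+$ and $U_+\wedge T^n$ are all elementary. The two outer vertical maps are isomorphisms by Lemma \ref{lm:collapse}. The upper right and lower left horizontal maps are isomorphisms by (A3), because $P$ and $T^n$ are invertible. Hence $s\circ f$ and $g\circ s$ are isomorphisms. Thus $s$ has a right inverse and a left inverse. So $s$ is an isomorphism, and so is $f=1_P\wedge\alpha_{U_+}$. As $P$ is invertible, $U_+$ belongs to $\mathcal C$.

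\smallskip
\noindent(2) \textit{The general case.} Suppose first that $Y$ is closed in an open subscheme $U\subset\AA^n$, with trivial normal bundle of rank $r$. Homotopy purity (\cite[\S 3, Th.~2.23]{MV99}) identifies $U/(U-Y)$ with the Thom space of that bundle. We get a distinguished triangle
$$
(U-Y)_+\longrightarrow U_+\longrightarrow Y_+\wedge T^r\longrightarrow(U-Y)_+[1].
$$
By (1), the first two terms are in $\mathcal C$. Hence so is $Y_+$.

Any smooth scheme has a finite open cover by schemes of this kind, and an open subscheme of such a scheme is again of this kind. We conclude by the Mayer--Vietoris triangle and induction on the number of members of the cover.
\end{proof}

\subsection{Passing to the hearts}

\begin{cor}\label{cor:unit}
For a homotopy module $F$, the unit $F\to\gamma_*\gamma_0^*F$ of \eqref{eq:adj0} is isomorphic to $1\otimes u:F\to F\otimes\uK$. It is an epimorphism, and it is an isomorphism if and only if $F$ is orientable.
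\end{cor}
\begin{proof}
As $\gamma_*$ is $t$-exact, this unit is obtained by applying $\pi_0$ to the unit $F\to\gamma_*\gamma^*F$ of \eqref{eq:adj}. By Theorem \ref{thm:proj} and (A1), the latter is isomorphic to $1\wedge u:F\to F\wedge\HH$. Both $F$ and $\HH$ are non-negative, so $\pi_0(F\wedge\HH)=F\otimes\uK$. For the second assertion, tensor the exact sequence \eqref{eq:Morel} with $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Let $G$ be in $\hmtr$. The composite
$$
\gamma_*G\longrightarrow\gamma_*\gamma_0^*\gamma_*G\longrightarrow\gamma_*G
$$
of the unit and the counit is the identity. The first map is an epimorphism by Corollary \ref{cor:unit}, so both maps are isomorphisms. Since $\gamma_*$ is conservative, the counit $\gamma_0^*\gamma_*G\to G$ is an isomorphism. This means that $\gamma_*$ is fully faithful. Its essential image then consists of the objects whose unit map is invertible. By Corollary \ref{cor:unit}, these are the orientable ones.

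\smallskip
(2) The canonical map is the composite
$$
\gamma_*G\otimes\gamma_*G'\to\gamma_*\gamma_0^*(\gamma_*G\otimes\gamma_*G')
\simeq\gamma_*(\gamma_0^*\gamma_*G\otimes\gamma_0^*\gamma_*G')\to\gamma_*(G\otimes G').
$$
The first arrow is an isomorphism because $\gamma_*G\otimes\gamma_*G'$ is orientable, as $\gamma_*G$ is. The last arrow is an isomorphism by (1).

The functor $\gamma_*$ sends the unit object of $\hmtr$ to $\pi_0(\HH)=\uK$, so it lifts to a functor with values in $\uK$-modules. Let $F$ be any $\uK$-module. The action is a retraction of the epimorphism $1\otimes u:F\to F\otimes\uK$, hence is inverse to it. Thus $F$ is orientable, its module structure is unique, and every morphism of homotopy modules between $\uK$-modules is linear. By (1), the lifted functor is an equivalence.

Finally, for $\uK$-modules $F$ and $F'$, the two actions $F\otimes\uK\otimes F'\rightrightarrows F\otimes F'$ agree after composition with the epimorphism $1\otimes u\otimes1$. So they are equal, and $F\otimes_{\uK}F'=F\otimes F'$. The equivalence is therefore monoidal.
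\end{proof}

\section{Further comments}\label{sec:comments}

\subsection{Modules over motivic cohomology}

\begin{num}
Let $\HH\text{-mod}$ be the homotopy category of strict modules over the ring spectrum $\HH$. According to \cite[\S 2]{RO08}, the adjunction \eqref{eq:adj} factors through an adjunction
$$
\Phi:\HH\text{-mod}\rightleftarrows\DM:\Psi,
$$
where $\Phi$ is monoidal and $\Phi(\E\wedge\HH)=\gamma^*\E$. The next statement is the main theorem of \cite{RO08} in characteristic $0$. In characteristic $p$, it is \cite[Th.~5.8]{HKO17} after inverting $p$.
\end{num}

\begin{cor}
Over any perfect field, and with integral coefficients, the functor $\Phi$ is an equivalence.
\end{cor}
\begin{proof}
On a free module $\E\wedge\HH$, the unit $1\to\Psi\Phi$ is the map $\alpha_\E$, which is invertible by Theorem \ref{thm:proj}. Free modules generate $\HH\text{-mod}$ and both functors commute with sums. So $\Phi$ is fully faithful. Its essential image is a localizing subcategory containing the generators $M(X)(m)[2m]$ of $\DM$.
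\end{proof}

\subsection{Cycle modules}

\begin{rem}
Morel's conjecture is also stated as an equivalence between orientable homotopy modules and Rost's cycle modules. This form follows by composing Theorem \ref{thm:main} with the equivalence between $\hmtr$ and cycle modules of \cite[Th.~3.4]{Deg11}. That equivalence plays no role in the proof above.
\end{rem}

\end{document}
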